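\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,booktabs,enumerate}

\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{MainCor}[MainThm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\lra}{\longrightarrow}

\title{The tautological ring of a very general Jacobian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
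We determine, in every genus $g$, the tautological subring of the rational Chow ring of the Jacobian of a very general pointed complex curve. It has no relations besides those found by Polishchuk, which proves his conjecture in its form for rational equivalence. It has a monomial basis indexed by pairs of partitions of total size $g$.

We also show that the tautological ring of the $n$th power of such a curve has only the obvious relations precisely when $g \geq 2n$.
\end{abstract}
\maketitle

\section{Statement of results}

Beauville \cite{B04} attached to every curve a ring of tautological cycles on its Jacobian, modulo algebraic equivalence, and Polishchuk \cite{P07} lifted it to the Chow ring. Let $(C,x_0)$ be a smooth connected projective pointed complex curve of genus $g \geq 1$, with canonical class $K$ and Jacobian $J$. All Chow groups have rational coefficients. Let $\ell \in \CH^1(C \times J)$ be the class of the Poincar\'e bundle trivialised along $\{x_0\} \times J$, let $\pi : C \times J \to J$ be the projection, and put $\eta = \tfrac12 K + [x_0]$. The \emph{tautological ring} $\cT \subset \CH^*(J)$ is generated by the classes
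$$p_n = \frac{\pi_*(\ell^{n+1})}{(n+1)!}, \qquad q_n = \frac{\pi_*(\eta\, \ell^{n})}{n!} \qquad (n \geq 1),$$
which are the components of the Fourier transforms of $C$ and of $\eta$. It is therefore a quotient of the polynomial ring $R = \bQ[p_1, p_2, \ldots, q_1, q_2, \ldots]$.

Polishchuk showed that the kernel of $R \to \cT$ is preserved by the operator
\begin{align*}
\cD = {}& \frac12 \sum_{m,n \geq 1} \binom{m+n}{n} p_{m+n-1}\, \partial_{p_m} \partial_{p_n}\\
&+ \sum_{m,n \geq 1} \binom{m+n-1}{n} q_{m+n-1}\, \partial_{q_m} \partial_{p_n} - \sum_{n \geq 1} q_{n-1}\, \partial_{p_n},
\end{align*}
in which $q_0 = g$. So the kernel contains the smallest $\cD$-stable ideal $I_g \subset R$ which contains all elements of codimension greater than $g$. He conjectured \cite{P05} that, modulo algebraic equivalence, a generic curve satisfies no further relations. The corresponding statement for rational equivalence, that the kernel is exactly $I_g$, is studied in Yin's thesis \cite{YinThesis}.

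Relations have been explored at length \cite{P05, P07, Moonen, Yin16}. Proving that a class does \emph{not} vanish has been harder. There are theorems of Ceresa \cite{Ceresa}, Fakhruddin \cite{Fakhruddin}, Green--Griffiths \cite{GG}, Ikeda \cite{Ikeda}, Voisin \cite{V14} and Yin \cite{YinThesis, Yin15}, but to our knowledge they treat particular classes or small genera, and the ring $\cT$ has not been determined for general $g$.

We approach this problem using chains of elliptic curves and an action of $\fsl_2$. To treat powers of $J$ and of $C$ at the same time, we adapt the method which Randal-Williams \cite{RW} used to compute the stable twisted cohomology of $\mathrm{Aut}(F_n)$ and of mapping class groups. One equips the objects being classified with maps to $K(V^*,2)$, for an auxiliary vector space $V$, and compares the resulting moduli space with a free commutative algebra. The answer is then taken apart using weights and Schur--Weyl duality for $GL(V)$. In \cite{RW} the comparison is a theorem of Madsen--Weiss type. We need a comparison which survives restriction to every Zariski open subset of the moduli space, and we obtain one in a range which turns out to be large enough to give all of $\cT$.

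\begin{MainThm}\label{thm:A}
For every $g \geq 1$ and very general $(C,x_0)$, the kernel of $R \to \cT$ is $I_g$.
\end{MainThm}

The proof also gives a basis. Both $p_n$ and $q_n$ have codimension $n$. We give them \emph{level} $n-1$ and $n$, and \emph{cost} $n$ and $n+1$, respectively, and extend these gradings additively to monomials. The \emph{weight} of an element of codimension $i$ and level $j$ is $w = 2i-j$, and multiplication by $t$ on $J$ acts on such an element by $t^w$. Thus the level is Beauville's grading \cite{B86}. We write $\cT^i_{(j)}$ for the part of codimension $i$ and level $j$.

\begin{MainThm}\label{thm:B}\mbox{}
\begin{enumerate}[(i)]
\item The monomials of cost at most $g$ span $\cT$ for every $(C,x_0)$, and are a basis for very general $(C,x_0)$.
\item For very general $(C,x_0)$ and $0 \leq j \leq i \leq g$, the dimension of $\cT^i_{(j)}$ is the coefficient of $x^j$ in
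$$\prod_{a=1}^{i-j} \frac{1}{1-x^a} \cdot \prod_{b=1}^{g-i} \frac{1}{1-x^b}.$$
The dimension of $\cT$ is the number of pairs of partitions of total size $g$.
\end{enumerate}
\end{MainThm}

These dimensions are listed for $g \leq 6$ in Appendix \ref{sec:tables}. We stress that our results concern rational equivalence. They do not settle the conjecture modulo algebraic equivalence.

\subsection{Torus bundles and twisted cohomology}

Let $L$ be a lattice, $V = L \otimes \bQ$, and $J_L = \Hom(L,J)$. In Section \ref{sec:decorated} we construct tautological classes on $J_L$, in the form of a ring homomorphism $\kappa$ out of
$$F(V) = \Sym^*\big(\Sym^{>1}(V) \oplus \Sym^{>0}(V)\big).$$
We write $P(v_1 \cdots v_a)$ for generators from the first summand and $Q(v_1 \cdots v_a)$ for those from the second. They have cost $a-1$ and $a+1$, respectively. Let $F(V)_{\leq g}$ be the span of the products of cost at most $g$. For $L = \bZ$ we recover the ring $R$. Let $H$ be the local system on $\cM_{g,1}$ given by $H^1(J;\bQ)$.

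\begin{MainThm}\label{thm:C}\mbox{}
\begin{enumerate}[(i)]
\item For every lattice $L$ and every dense open substack $U \subset \cM_{g,1}$, taking cycle classes gives an injection
$$F(V)_{\leq g} \lra \bigoplus_{j,w} H^j(U; \wedge^w(H \otimes V)).$$
\item For very general $(C,x_0)$ the map $\kappa : F(V)_{\leq g} \to \CH^*(J_L)$ is injective for every $L$.
\end{enumerate}
\end{MainThm}

\subsection{Powers of the curve}

Let $R^*(C^n) \subset \CH^*(C^n)$ be the subring generated by the diagonals and the pullbacks of $K$ and $[x_0]$. Write $\Delta_S : C \to C^S$ for the small diagonal. A \emph{standard class} is an external product, over the parts $S$ of a partition of $\{1,\ldots,n\}$, of classes $\Delta_{S*}(1)$, $\Delta_{S*}(K)$, or (if $|S|=1$) $[x_0]$. The self-intersection formula for the diagonal shows that the standard classes span $R^*(C^n)$. Call a class \emph{primitive} if, in each coordinate, both its restriction to $x_0$ and its pushforward vanish.

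\begin{MainThm}\label{thm:D}
Let $(C,x_0)$ be very general.
\begin{enumerate}[(i)]
\item The standard classes are a basis of $R^*(C^n)$ if and only if $g \geq 2n$.
\item If $g \geq 2n$ and $\lambda \vdash n$, then the multiplicity of the Specht module $S^\lambda$ in the primitive part of $R^*(C^n)$ equals that of the Schur functor $S_\lambda$ in $F$.
\item For all $g$ and $n$ we have $\dim R^*(C^n)^{\Sigma_n} = \sum_{w=0}^n (n-w+1)\, t_w$, where $t_w$ is the number of monomials in $R$ of weight $w$ and cost at most $g$.
\end{enumerate}
\end{MainThm}

The functor $F$ is the tensor product of the two functors which govern the stable twisted cohomology of $\mathrm{Out}(F_n)$ and of $\mathrm{Aut}(F_n)$ in \cite{RW}. The case $n=2$ of (i) contains the theorem of Green--Griffiths \cite{GG} that $K \times K - (2g-2)\Delta_*(K)$ is non-zero on the square of a very general curve of genus $g \geq 4$.

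\subsection{The range without relations}

As a first use of Theorem \ref{thm:B}, we locate the bidegrees in which $\cT$ looks like a polynomial ring.

\begin{MainCor}
Let $(C,x_0)$ be very general and $0 \leq j \leq i$. The monomials of codimension $i$ and level $j$ are linearly independent in $\CH^i(J)$ if and only if $i+j \leq g$.
\end{MainCor}
\begin{proof}
By Theorem \ref{thm:B} (i) they are independent if and only if all of them have cost at most $g$. The cost of such a monomial is $i$ plus the number of its factors $q_n$. The largest possible value is $i+j$, attained by $p_1^{i-j} q_1^j$.
\end{proof}

\subsection*{Relation to earlier work}

Section \ref{sec:decorated} adapts \cite{RW}. Weight decompositions for abelian schemes are classical \cite{B86, DM}, and the comparison of tautological classes on powers of curves with twisted classes is developed in \cite{PTY}. Detecting cycles by degenerating to curves of compact type, including the principle of Lemma \ref{lem:special}, is due to Fakhruddin and Yin \cite{Fakhruddin, YinThesis, Yin15}. Yin used test curves built from components of low genus to show that individual tautological classes do not vanish. The use of holomorphic forms goes back to Mumford \cite{Mumford}. Proposition \ref{prop:D} and the action of $\fsl_2$ are Polishchuk's \cite{P07}. Our basis is reminiscent of Pandharipande's basis for the $\kappa$-ring of curves of compact type \cite{Pand}. What is added here is a test family for every monomial of cost at most $g$, and a filtration of $R$ which shows that these tests detect everything.

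\section{Curves decorated by torus bundles}\label{sec:decorated}

Let $\mathcal{C} \to M$ be a family of stable pointed curves of compact type over a smooth base. The line bundles having degree zero on every component form an abelian scheme $\cJ \to M$. There is a universal line bundle on $\mathcal{C} \times_M \cJ$, trivialised along the marked point, whose class we again call $\ell$. We define $\eta$ using the relative dualising sheaf.

For a lattice $L$, the abelian scheme $\cJ_L = \Hom(L, \cJ)$ classifies topologically trivial bundles for the torus $T = \Hom(L, \bC^\times)$, trivialised at the marked point. Its fibre over a smooth curve $C$ is homotopy equivalent to the space of nullhomotopic based maps from $C$ to $BT \simeq K(\Hom(L,\bZ),2)$. Thus $\cJ_L$ is an algebraic version of the decorated moduli spaces of \cite{RW}.

Each $v \in L$ defines a map $\cJ_L \to \cJ$, and so a class $\ell_v \in \CH^1(\mathcal{C} \times_M \cJ_L)$ which is additive in $v$. Writing $\pi$ for the projection to $\cJ_L$, we define a ring homomorphism $\kappa : F(V) \to \CH^*(\cJ_L)$ by
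$$P(v_1 \cdots v_a) \longmapsto \pi_*(\ell_{v_1} \cdots \ell_{v_a}), \qquad Q(v_1 \cdots v_a) \longmapsto \pi_*(\eta\, \ell_{v_1} \cdots \ell_{v_a}).$$
It commutes with base change and is natural for homomorphisms of lattices. We give both of these generators weight $a$.

\begin{lem}\label{lem:weights}
For an open substack $U \subset \cM_{g,1}$ there is a canonical decomposition
$$H^k(\cJ_L|_U;\bQ) = \bigoplus_{j+w=k} H^j(U; \wedge^w(H \otimes V)),$$
and $\kappa$ sends elements of weight $w$ to the summands with that value of $w$.
\end{lem}
\begin{proof}
The fibre has cohomology $\wedge^*(H \otimes V)$. Multiplication by $2$ on $L$ acts on the Leray spectral sequence, by the scalar $2^w$ on row $w$. As these scalars are distinct, all differentials vanish and the filtration is split by the generalised eigenspaces. By naturality, $\kappa$ sends an element of weight $w$ to an eigenvector with eigenvalue $2^w$.
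\end{proof}

A \emph{decorated partition} $\Pi$ of $\{1,\ldots,n\}$ is a partition in which each part has been given a type, $P$ or $Q$, with parts of size 1 always having type $Q$. Let $\cP_n$ be the set of these. A part $S$ has cost $c(S) = |S|-1$ if it has type $P$ and $c(S) = |S|+1$ if it has type $Q$. The cost of $\Pi$ is the sum of the costs of its parts.

Let $e_1, \ldots, e_n$ be the basis of $\bZ^n$. To $\Pi$ we associate the product over its parts of $P(\prod_{s \in S} e_s)$ or $Q(\prod_{s \in S} e_s)$, according to type. This identifies $\bQ\{\cP_n\}$ with the \emph{multilinear part} of $F(\bQ^n)$, on which a diagonal matrix acts by its determinant. We write $\kappa_\Pi = \prod_S \kappa_S \in \CH^*(\cJ^n)$ for the corresponding class, and $\ell_s$ for $\ell_{e_s}$.

\begin{lem}\label{lem:SW}
Suppose given a subspace $N(L) \subset F(V)$ for each lattice $L$, compatibly with all homomorphisms of lattices. Put $N_n = N(\bZ^n) \cap \bQ\{\cP_n\}$. Then
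$$N(L) = \bigoplus_{n \geq 0} V^{\otimes n} \otimes_{\Sigma_n} N_n \quad \text{inside} \quad F(V) = \bigoplus_{n \geq 0} V^{\otimes n} \otimes_{\Sigma_n} \bQ\{\cP_n\}.$$
\end{lem}
\begin{proof}
The action of the scalar $2$ shows that $N(L)$ is graded by weight. On the part of weight $n$ we may clear denominators, so this part is compatible with all rational linear maps. It is therefore a subfunctor of a homogeneous polynomial functor of degree $n$ on $\bQ$-vector spaces. By Schur--Weyl duality \cite[I, Appendix A]{Macdonald}, taking the multilinear part is an equivalence from such functors to representations of $\Sigma_n$, with inverse $V^{\otimes n} \otimes_{\Sigma_n} -$.
\end{proof}

\section{Chains of elliptic curves}

This section proves the following multilinear form of Theorem \ref{thm:C}.

\begin{thm}\label{thm:indep}
For every dense open substack $U \subset \cM_{g,1}$, the classes $\kappa_\Pi$ with $\Pi \in \cP_n$ of cost at most $g$ are linearly independent in $H^*(\cJ^n|_U;\bQ)$.
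\end{thm}

Our test curves are singular, so they do not lie in $U$. The next lemma allows us to reach them.

\begin{lem}\label{lem:special}
Let $X \to M$ be a smooth proper morphism, and $B \to M$ a morphism, with $M$ and $B$ smooth irreducible varieties. If $\alpha \in H^*(X;\bQ)$ vanishes over a dense open subset of $M$, then its pullback to $X \times_M B$ vanishes over a dense open subset of $B$.
\end{lem}
\begin{proof}
Replacing $M$ by $B \times M$ and $B$ by the graph, we may assume that $B$ is a subvariety of $M$. Near the generic point of $B$ there is a flag of smooth irreducible subvarieties from $B$ to $M$, each a divisor in the next. So by induction we may assume that $B$ is a divisor.

After removing a closed subset of $M$ not containing $B$, the normal bundle of $B$ is trivial and $\alpha$ vanishes over $M \setminus B$. By the Gysin sequence $\alpha = i_* \beta$ for some $\beta$, where $i : X|_B \to X$ is the inclusion. Then $i^*\alpha$ is the product of $\beta$ with the first Chern class of the normal bundle, which is zero.
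\end{proof}

\subsection{The test families}

Fix an elliptic curve $E$ and a decorated partition $\Pi$ of cost $c \leq g$. For each part $S$ of $\Pi$ take a chain of $c(S)$ copies of $E$, and take $g-c$ further chains of length one. This gives $g$ curves $E_v$ in all. We write $u<v$ if $E_u$ comes before $E_v$ in the same chain.

On each $E_u$ which is not last in its chain choose a point $z_u \neq 0$, and glue it to the origin of the next curve. Attach the origins of the first curves of the chains to fixed distinct points of a $\bP^1$, and let $x_0$ be another point of this $\bP^1$. If there is only one chain, omit the $\bP^1$ and let $x_0$ be the origin of the first curve.

As the $z_u$ vary we obtain a family of stable pointed curves of compact type and genus $g$. Its base is $B = (E \setminus \{0\})^b \subset \bar{B} = E^b$, where $b$ is the number of points $z_u$. Its Jacobian is the constant abelian variety $A = E^g$. We write $a_{v,s}$ for the coordinates on $A^n$, where $1 \leq s \leq n$.

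Let $\lambda(y,a) \in H^1(E) \otimes H^1(E)$ be the class of the normalised Poincar\'e bundle of $E$. This is a non-degenerate tensor of Hodge type $(1,1)$. Define classes on $\bar{B} \times A^n$ by
$$\zeta_{u,s} = \lambda(z_u, a_{u,s}), \qquad \phi_{v,s} = \sum_{u<v} \zeta_{u,s}, \qquad \theta_{v;s,s'} = \int_{y \in E} \lambda(y,a_{v,s})\, \lambda(y,a_{v,s'}).$$
For $s \neq s'$ the class $\theta_{v;s,s'}$ is non-zero, and has degree one in each of $a_{v,s}$ and $a_{v,s'}$.

\begin{lem}\label{lem:formula}
Let $S' \subset \{1,\ldots,n\}$ be a part of any decorated partition. On this family the cohomology class of $\kappa_{S'}$ is the restriction of the class
\begin{align*}
\tilde\kappa_{S'} &= \sum_v \sum_{\{s,s'\} \subset S'} \theta_{v;s,s'} \prod_{t \in S' \setminus \{s,s'\}} \phi_{v,t} && \text{if $S'$ has type $P$,}\\
\tilde\kappa_{S'} &= \sum_v \prod_{t \in S'} \phi_{v,t} && \text{if $S'$ has type $Q$}
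\end{align*}
on $\bar{B} \times A^n$.
\end{lem}
\begin{proof}
The class $\ell_s$ vanishes on the rational component. On $E_v$ it is $\lambda(y,a_{v,s})$ plus a class from $B \times A^n$, and this second class is the restriction of $\ell_s$ to the origin of $E_v$. Proceeding along the chain gives
$$\ell_s|_{E_v} = \lambda(y,a_{v,s}) + \phi_{v,s}.$$
The map $\pi_*$ is the sum of the integrals over the components. In the expansion of $\prod_{s \in S'} \ell_s$, only terms with exactly two factors involving $y$ have non-zero integral over $E_v$. This gives the first formula.

The dualising sheaf restricts on $E_v$ to the divisor of the nodes lying on it. The class $\ell_s$ vanishes at $x_0$ and at the origin of the first curve of each chain. Every other node is the origin of some $E_v$, where $\ell_s = \phi_{v,s}$. Such a node is counted on two components, so has coefficient $1$ in $\eta$. This gives the second formula.
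\end{proof}

Let $\rho$ be the quotient map of the ring $H^*(\bar{B} \times A^n;\bC)$ by the ideal generated by the forms $d\bar{z}_u$. Then $\rho(\zeta_{u,s})$ is a non-zero multiple of $dz_u \wedge d\bar{a}_{u,s}$. In particular
\begin{equation}\label{eq:square}
\rho(\zeta_{u,s}\, \zeta_{u,t}) = 0.
\end{equation}

\begin{lem}\label{lem:forms}
Let $B' \to B$ be an \'etale map from a non-empty variety. If a class in $H^*(\bar{B} \times A^n;\bQ)$ vanishes on $B' \times A^n$, then it is annihilated by $\rho$.
\end{lem}
\begin{proof}
The kernel of $H^j(\bar{B};\bQ) \to H^j(B';\bQ)$ is a Hodge substructure. A non-zero holomorphic $j$-form on $\bar{B}$ pulls back to a non-zero holomorphic form on a suitable smooth compactification of $B'$, and such a form has non-zero class in $H^j(B';\bC)$ by \cite[\S 3.2]{Deligne}. So the kernel has no component of type $(j,0)$, and lies in the ideal generated by the $d\bar{z}_u$. The claim follows by the K\"unneth theorem.
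\end{proof}

\subsection{Proof of Theorem \ref{thm:indep}}

Suppose that a non-trivial combination $\sum_{\Pi'} m_{\Pi'} \kappa_{\Pi'}$, over decorated partitions of cost at most $g$, vanishes over $U$. Among those with non-zero coefficient choose a $\Pi$ with as many parts as possible, and form its test family $B$.

The stack of stable pointed curves of compact type is smooth and irreducible, and the classes $\kappa_{\Pi'}$ are defined over all of it. Choose an irreducible \'etale chart $M$ for this stack whose image meets that of $B$. Apply Lemma \ref{lem:special} to $M$ and to a component of the fibre product of $B$ and $M$, which is \'etale over $B$. Together with Lemmas \ref{lem:formula} and \ref{lem:forms} this gives
\begin{equation}\label{eq:test}
\sum_{\Pi'} m_{\Pi'}\, \rho(\tilde\kappa_{\Pi'}) = 0, \qquad \text{where } \tilde\kappa_{\Pi'} = \prod_{S' \in \Pi'} \tilde\kappa_{S'}.
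\end{equation}

Restrict this identity to the abelian subvariety of $A^n$ on which $a_{v,s} = 0$ unless $E_v$ belongs to the chain of the part of $\Pi$ containing $s$. Each summand of $\tilde\kappa_{S'}$ involves only one chain, and involves a coordinate $a_{v,s}$ for every $s \in S'$. So $\tilde\kappa_{S'}$ restricts to zero unless $S'$ is contained in a part of $\Pi$. Thus only refinements $\Pi'$ of $\Pi$ contribute to \eqref{eq:test}. By the choice of $\Pi$, those with non-zero coefficient have the same parts as $\Pi$, and can differ from it only in their types.

For such a $\Pi'$, the degree of the restricted class in the $dz_u$ belonging to the chain of $S$ is $|S|-2$ if $S$ has type $P$ in $\Pi'$, and is $|S|$ if it has type $Q$. Different $\Pi'$ therefore contribute to different K\"unneth summands. As $m_\Pi \neq 0$, the restriction of $\rho(\tilde\kappa_\Pi)$ must vanish.

This restriction is an external product over the parts $S$ of $\Pi$, and we show that each factor is non-zero. Let $E_v$ be the last curve in the chain of $S$.

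If $S$ has type $P$ then the chain has length $|S|-1$. By \eqref{eq:square}, a product of $|S|-2$ classes $\zeta_{u,t}$ survives only if the indices $u$ are distinct, so only the last curve contributes in Lemma \ref{lem:formula}. The factor is
$$\sum_{\{s,s'\} \subset S}\ \sum_{\sigma} \theta_{v;s,s'} \prod_{t \in S \setminus \{s,s'\}} \rho(\zeta_{\sigma(t),t}),$$
where $\sigma$ runs over the bijections from $S \setminus \{s,s'\}$ to $\{u \mid u<v\}$.

If $S$ has type $Q$ then the chain has length $|S|+1$. In the same way the factor is
$$\sum_\sigma \prod_{t \in S} \rho(\zeta_{\sigma(t),t}),$$
where $\sigma$ runs over the bijections from $S$ to $\{u \mid u<v\}$.

In both cases the terms are non-zero and lie in distinct K\"unneth summands of the cohomology of the abelian subvariety. So each factor is non-zero, which is a contradiction. \qed

\section{An upper bound from $\fsl_2$}

We now take $L = \bZ$ and a single smooth curve, so that $\kappa$ is the map $R \to \cT$. Put
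$$\delta = [\Delta] - [\{x_0\} \times C] - [C \times \{x_0\}] \in \CH^1(C \times C).$$
This is the pullback of $\ell$ along the map $\iota : C \to J$ given by $y \mapsto \mathcal{O}(y-x_0)$. It satisfies $\delta^2 = -2\Delta_*(\eta)$.

\subsection{Polishchuk's operator}

The following is from \cite{P07}. We include a proof in order to fix normalisations.

\begin{prop}\label{prop:D}
The kernel of $\kappa : R \to \cT$ is stable under $\cD$, and hence contains $I_g$.
\end{prop}
\begin{proof}
For $t \in \bZ$ let $\tau_t : C \times J \to J$ be the map $(y,a) \mapsto a + t\,\iota(y)$. The pullback of $\ell$ along $\mathrm{id}_C \times \tau_t$ is $\ell + t\delta$. So $\tau_t^* p_n$ and $\tau_t^* q_n$ are polynomials in $t$ with coefficients in $\CH^*(C \times J)$. Using $\ell \cdot [x_0] = 0$ and the formula for $\delta^2$, and setting $p_0=0$, we find
\begin{align*}
\tau_t^* p_n &= p_n + t\, p_n' - t^2\, \frac{\eta\, \ell^{n-1}}{(n-1)!} + O(t^3), & p_n' &= \frac{\ell^n}{n!} - [x_0]\, p_{n-1},\\
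\tau_t^* q_n &= q_n + t\, q_n', & q_n' &= \frac{\eta\, \ell^{n-1}}{(n-1)!} - [x_0]\, q_{n-1}.
\end{align*}
A product of two zero-cycles on $C$ vanishes, so $\pi_*(q_m' q_n') = 0$ and
$$\pi_*(p_m' p_n') = \binom{m+n}{n} p_{m+n-1}, \qquad \pi_*(q_m' p_n') = \binom{m+n-1}{n} q_{m+n-1}.$$
By Taylor's formula, for $r \in R$ the coefficient of $t^2$ in $\pi_* \tau_t^* \kappa(r)$ is therefore $\kappa(\cD r)$. If $\kappa(r) = 0$ then this polynomial vanishes at all integers, so $\kappa(\cD r)=0$. Finally, the kernel contains everything of codimension greater than $g = \dim J$.
\end{proof}

The operator $\cD$ preserves the level and lowers the weight by $2$. Let $w$ denote the operator which multiplies each monomial by its weight. Then
$$[\cD, p_1] = \sum_{n \geq 1} (n+1)\, p_n \partial_{p_n} + \sum_{m \geq 1} m\, q_m \partial_{q_m} - g = w - g.$$
So $e = p_1$, $f = -\cD$ and $h = w-g$ define an action of $\fsl_2$ on $R$ which preserves the level. The ideal $I_g$ is bigraded and stable under this action, and $R/I_g$ is finite-dimensional.

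\subsection{Filtering by the number of factors}

\begin{prop}\label{prop:upper}
The dimension of $R/I_g$ is at most the number of monomials of cost at most $g$.
\end{prop}
\begin{proof}
Let $R_{\leq k}$ be spanned by the monomials having at most $k$ factors other than $p_1$, counted with multiplicity. The formula for $\cD$ shows that each $R_{\leq k}$ is an $\fsl_2$-submodule. Give $R/I_g$ the quotient filtration, and let $G_{k,j}$ be the level $j$ part of its $k$th graded piece. This is a finite-dimensional $\fsl_2$-module.

Let $W_{k,j}$ be the span of the monomials of level $j$ which have exactly $k$ factors, none of them $p_1$. The image of the natural map $\psi : W_{k,j} \to G_{k,j}$ generates $G_{k,j}$ under $e$.

The space $W_{k,j}$ has an $\fsl_2$-action of its own, by the derivations $e'$, $f'$, $h'$ for which each pair $(p_{a+1}, q_a)$ with $a \geq 1$ spans the standard representation. Explicitly $f' = \sum_{a \geq 1} q_a \partial_{p_{a+1}}$, and $h'$ acts by $2u-k$ on a monomial with $u$ factors of the form $p_n$. Such a monomial has weight $j+2u$. On $W_{k,j}$ the second-order terms of $\cD$ lower the number of factors, so they take values in $R_{\leq k-1}$. Writing $d = g-j-k$, we conclude that
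$$f \psi = \psi f' \qquad \text{and} \qquad h \psi = \psi h' - d\, \psi.$$

In other words, $\psi$ is annihilated by $f$ and has $h$-eigenvalue $-d$ in the finite-dimensional $\fsl_2$-module $\Hom(W_{k,j}, G_{k,j})$. If $d<0$ this forces $\psi = 0$, and so $G_{k,j} = 0$. If $d \geq 0$ then $\psi$ generates a submodule $Z$ of dimension at most $d+1$. Evaluation $Z \otimes W_{k,j} \to G_{k,j}$ is a map of $\fsl_2$-modules whose image contains that of $\psi$, so it is surjective. In either case
$$\dim G_{k,j} \leq \max(g-j-k+1,\, 0) \cdot \dim W_{k,j}.$$

A monomial $r \in W_{k,j}$ has cost $j+k$. So the right-hand side counts the monomials $p_1^m r$ of cost at most $g$ with $r \in W_{k,j}$. Summing over $k$ and $j$ gives the result.
\end{proof}

\section{Proof of the main theorems}

\subsection{Proof of Theorem \ref{thm:C}}

Let $N(L)$ be the kernel of the map $F(V)_{\leq g} \to H^*(\cJ_L|_U;\bQ)$. These subspaces are compatible with homomorphisms of lattices, and their multilinear parts vanish by Theorem \ref{thm:indep}. So $N(L)=0$ by Lemma \ref{lem:SW}. With Lemma \ref{lem:weights} this proves (i).

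For (ii) we use the following standard facts about a cycle on the total space of a smooth projective family over a smooth irreducible complex variety \cite[\S 3.1]{VBook}. The set of points over which the cycle vanishes in the rational Chow group of the fibre is a countable union of closed subvarieties. If this set is the whole base, then the cycle vanishes in the rational Chow group over a dense open subset.

Apply this to $\kappa(r)$, for a non-zero $r \in F(V)_{\leq g}$, over a connected finite \'etale cover of $\cM_{g,1}$ by a variety. If $\kappa(r)$ vanished on every fibre, then its cohomology class would vanish over the preimage of some dense open $U \subset \cM_{g,1}$. By transfer it would vanish over $U$, contradicting (i). So $\kappa(r)$ is non-zero outside a countable union of proper closed subvarieties. Up to isomorphism there are only countably many pairs $(L,r)$, which proves (ii). \qed

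\subsection{Proof of Theorems \ref{thm:A} and \ref{thm:B}}

By Proposition \ref{prop:D} there is a surjection $R/I_g \to \cT$ for every pointed curve. For a very general one, the monomials of cost at most $g$ are linearly independent in $\cT$, by Theorem \ref{thm:C} (ii) with $L = \bZ$. By Proposition \ref{prop:upper} they are then a basis of $R/I_g$, and the surjection is an isomorphism. This proves Theorem \ref{thm:A}. Since $R/I_g$ does not depend on the curve, it also proves Theorem \ref{thm:B} (i).

A monomial of codimension $i$ and level $j$ has exactly $i-j$ factors of the form $p_n$. It has cost at most $g$ if and only if it has at most $g-i$ factors of the form $q_n$. Recording the levels of the factors identifies these monomials with pairs of partitions of total size $j$, having at most $i-j$ and at most $g-i$ parts respectively. This gives the generating function in Theorem \ref{thm:B} (ii).

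Finally, adjoin a symbol $q_0$ of cost $1$, and use it to pad each basis monomial to cost exactly $g$. There are now two symbols of each positive cost, so the padded monomials correspond to pairs of partitions of total size $g$. \qed

\subsection{Proof of Theorem \ref{thm:D}}

We first compare $C^n$ with $J^n$.

\begin{lem}\label{lem:compare}
The classes $\kappa_\Pi \in \CH^*(J^n)$, for $\Pi \in \cP_n$, satisfy the same linear relations as their pullbacks along $\iota^n : C^n \to J^n$.
\end{lem}
\begin{proof}
Pulling back replaces each $\ell_s$ in the definition of $\kappa_\Pi$ by a copy of $\delta$. View $\ell$ as a correspondence from $C$ to $J$. Since $\ell$ vanishes along $x_0$ and $\pi_* \ell = 0$, its composition with the correspondence $\delta$ is again $\ell$. So applying $\ell$ in each of the $n$ coordinates sends $(\iota^n)^* \kappa_\Pi$ back to $\kappa_\Pi$.
\end{proof}

For any smooth projective $Y$ and $\alpha \in \CH^*(C \times Y)$ we have
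$$\alpha = 1 \times \alpha|_{x_0} + [x_0] \times \mathrm{pr}_{Y*}(\alpha) + \delta_*(\alpha),$$
and the three operations on the right are orthogonal projectors. Restricting a coordinate to $x_0$, and pushing forward along a coordinate, both take standard classes to multiples of standard classes. Applying the decomposition in every coordinate therefore gives a $\Sigma_n$-equivariant isomorphism
\begin{equation}\label{eq:decomp}
R^*(C^n) \cong \bigoplus_{\{1,\ldots,n\} = S_0 \sqcup S_1 \sqcup S_2} R^*(C^{S_1})_{\mathrm{prim}}.
\end{equation}
Here the coordinates in $S_0$ carry the class $1$, and those in $S_2$ carry $[x_0]$.

The projector onto the primitive part applies $\delta_*$ in each coordinate. It annihilates a standard class if that class has a part of size one labelled by $1$ or by $[x_0]$. The remaining standard classes correspond to the $\Pi \in \cP_n$, and it sends each to a non-zero multiple of $(\iota^n)^*\kappa_\Pi$. Let $N(L)$ now be the kernel of $\kappa : F(V) \to \CH^*(J_L)$, with multilinear parts $N_n$. By Lemma \ref{lem:compare},
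\begin{equation}\label{eq:prim}
R^*(C^n)_{\mathrm{prim}} \cong \bQ\{\cP_n\}/N_n.
\end{equation}
The number of standard classes is the sum of $|\cP_{|S_1|}|$ over the index set of \eqref{eq:decomp}. So they are a basis if and only if $N_m = 0$ for all $m \leq n$.

A decorated partition of $\{1,\ldots,m\}$ has cost at most $2m$. If $g \geq 2n$ then Theorem \ref{thm:C} (ii) shows that $N_m = 0$ for all $m \leq n$. If $g<2n$ then $q_1^n$ has weight $n$ and cost greater than $g$. By Theorem \ref{thm:B} (i) there is then a non-zero element of weight $n$ in $N(\bZ)$, and so $N_n \neq 0$ by Lemma \ref{lem:SW}. This proves (i).

When $g \geq 2n$ the primitive part is thus $\bQ\{\cP_n\}$, the multilinear part of $F$. Hence (ii) follows by Schur--Weyl duality.

For (iii), apply Lemma \ref{lem:SW} with $L = \bZ$ and use \eqref{eq:prim}. This identifies the coinvariants of $\Sigma_w$ on $R^*(C^w)_{\mathrm{prim}}$, and so also the invariants, with the weight $w$ part of $\cT$. That has dimension $t_w$ by Theorem \ref{thm:B} (i). The index set of \eqref{eq:decomp} has $n-w+1$ orbits with $|S_1| = w$, and each contributes $t_w$ to the dimension of the invariants. \qed

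\appendix

\section{Tables}\label{sec:tables}

The table gives $\dim \cT^i_{(j)}$ for a very general pointed curve, as computed from Theorem \ref{thm:B} (ii). Each entry lists the dimensions for $i = j, \ldots, g$. In level $j=0$ every dimension is $1$, and levels $j \geq g$ vanish.

\begin{center}
\small
\begin{tabular}{c|ccccc|c}
\toprule
$g$ & $j=1$ & $j=2$ & $j=3$ & $j=4$ & $j=5$ & $\dim \cT$\\
\midrule
1 & & & & & & 2\\
2 & 1,1 & & & & & 5\\
3 & 1,2,1 & 1,1 & & & & 10\\
4 & 1,2,2,1 & 2,3,2 & 1,1 & & & 20\\
5 & 1,2,2,2,1 & 2,4,4,2 & 2,4,2 & 1,1 & & 36\\
6 & 1,2,2,2,2,1 & 2,4,5,4,2 & 3,6,6,3 & 3,5,3 & 1,1 & 65\\
\bottomrule
\end{tabular}
\end{center}

\end{document}
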